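\documentclass[twoside]{article}
\usepackage{amsmath,amssymb,amsthm}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\makeatletter
\let\c@equation\c@theorem
\makeatother
\renewcommand{\theequation}{\thetheorem}

\newcommand{\reals}{\mathbb{R}}
\newcommand{\complexs}{\mathbb{C}}
\newcommand{\integers}{\mathbb{Z}}
\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\syp}{\mathfrak{sp}}
\newcommand{\spin}{\mathfrak{spin}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fs}{\mathfrak{s}}
\DeclareMathOperator{\rk}{rk}
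\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}

\begin{document}
\title{Curvature homogeneous manifolds: the optimal order in Singer's
theorem and a conjecture of Gromov}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a Riemannian manifold of dimension $n\ge5$ is locally
homogeneous if the curvature tensor and its first $n-3$ covariant
derivatives look the same at all points, and that $n-4$ derivatives do
not suffice. In dimension four the right number is two.

On every torus of dimension at least four we construct an infinite
dimensional family of non-isometric metrics with one and the same
curvature tensor. This disproves a conjecture of Gromov.
\end{abstract}

\section{Introduction}
\label{sec:intro}

A Riemannian manifold is curvature homogeneous up to order $k$ if any
two of its tangent spaces are related by a linear isometry which
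preserves $R,\nabla R,\dots,\nabla^kR$. In 1960, Singer \cite{Singer}
showed that this forces local homogeneity once $k$ is large compared to
the dimension $n$. This leaves the problem of finding the smallest $k$
that will do.

Singer's argument counts the steps in a chain of subalgebras of
$\so(n)$, and works for $k=n(n-1)/2$. Gromov \cite[p.~165]{Gromov}
lowered this to about $3n/2$. The longest chains of connected subgroups
of $SO(n)$ have about $5n/4$ steps, by Burness, Liebeck and Shalev
\cite{BLS}, and this is what counting alone can give. In the other
direction, examples of Takagi \cite{Takagi} and Sekigawa
\cite{Sekigawa75} show that $k=0$ is not enough. Many further examples
of order zero are described in \cite{KTV1,KTV2,BKV}. Meusers
\cite{Meusers} found homogeneous spaces for which Singer's chain is
arbitrarily long, and there are non-homogeneous examples of every order
with indefinite metric \cite{GN}. To our knowledge, however, no
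non-homogeneous Riemannian example was known even for $k=1$; compare
\cite{Gilkey}.

We solve the problem in all dimensions. The smallest sufficient order is
$n-3$ if $n\ge5$, and it is $n-2$ if $n=3,4$. The case $n=3$ is due to
Sekigawa \cite{Sekigawa77}, and the sufficiency of order two for $n=4$
to Sekigawa, Suga and Vanhecke \cite{SSV92}. Their later paper
\cite{SSV95} is generally quoted for the statement that order one
suffices in dimension four. Proposition \ref{dim4} is a counterexample
to that statement. We list all of its connection and curvature forms,
so that it can be checked by hand.

The examples for $n\ge5$ come from the method by which Schick
\cite[Section 2]{Schick} compares curvature bounds with coordinate
bounds near a boundary. In a geodesic collar one uses a synchronous
frame, that is, a frame parallel along the normal geodesics. Metric,
second fundamental form and curvature are then linked by ordinary
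differential equations, and covariant derivatives agree with ordinary
ones up to terms of lower order. In \cite{Schick} this transports
estimates from one order to the next. We use it to prescribe the
covariant derivatives of the curvature one order at a time, and to hide
an arbitrary function in $\nabla^{n-3}R$. The closest earlier
constructions are those of Kowalski, Tricerri and Vanhecke
\cite{KTV1,KTV2}, who deform homogeneous metrics without changing $R$,
and the left invariant metrics on solvable groups in \cite{Meusers}. We
claim no novelty for the homogeneous members of our family.

For the upper bound, the new point is that the Ricci identity stops
Singer's chain as soon as one of its steps has an abelian quotient. So
only chains of semisimple algebras have to be counted.

The last section deals with closed manifolds. Gromov conjectured that on
a closed manifold the isometry classes of metrics with a prescribed
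curvature tensor form a finite dimensional space; see \cite{TV89} and
\cite[Chapter 12]{BKV}. It is known that compactness cannot be dropped
\cite{KTV1}, and that closed curvature homogeneous manifolds need not be
locally homogeneous, as the isoparametric hypersurfaces of \cite{FKM}
show. We prove that the conjecture fails on the torus $T^n$ for each
$n\ge4$, even if $n-4$ derivatives of the curvature are prescribed as
well. We do not decide it in dimension three.

\section{Curvature homogeneity versus local homogeneity}
\label{sec:order}

\begin{definition}\label{notation}
Throughout, $M$ is a connected smooth Riemannian manifold of dimension
$n$, not necessarily complete, and $V=\reals^n$. An orthonormal frame
$(e_A)$ identifies tensors on $M$ with tensors on $V$. The action of
$Y\in\so(n)$ on a tensor $\tau$, as a derivation, is written
$Y\cdot\tau$. The direction of differentiation is the first argument of
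$\nabla\tau$.

A local orthonormal frame field has a dual coframe $(\theta^A)$ and a
connection form $\omega=(\omega_{AB})$, where
$\nabla e_B=\sum_A\omega_{AB}e_A$. We omit the wedge sign in products of
forms. The structure equations are
\begin{equation*}
 d\theta^A=-\sum_B\omega_{AB}\theta^B,\qquad
 \Omega_{AB}=d\omega_{AB}+\sum_C\omega_{AC}\omega_{CB},
\end{equation*}
and the second Bianchi identity is
\begin{equation}\label{bianchi}
 d\Omega_{AB}+\sum_C(\omega_{AC}\Omega_{CB}+\omega_{BC}\Omega_{AC})=0 .
\end{equation}
Note that \eqref{bianchi} also holds with $\theta^A\theta^B$ in place of
$\Omega_{AB}$. A form is called \emph{constant} if its coefficients in
the coframe are constant.
\end{definition}

\begin{definition}\label{def_CH}
$M$ is \emph{curvature homogeneous up to order $k$}, or satisfies
$(H_k)$, if there are tensors $R_0,\dots,R_k$ on $V$ such that every
point has an orthonormal frame in which $\nabla^jR=R_j$ for
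$0\le j\le k$. Such frames are called \emph{adapted}. We put
\begin{equation*}
 \fg_j:=\{Y\in\so(n)\mid Y\cdot R_0=\dots=Y\cdot R_j=0\},
 \qquad 0\le j\le k .
\end{equation*}
A locally homogeneous manifold satisfies $(H_k)$ for all $k$. Its
\emph{Singer invariant} is the least $j\ge0$ with $\fg_j=\fg_{j+1}$.
\end{definition}

We use Singer's theorem in its local form.

\begin{theorem}[\cite{Singer,NT}]\label{singer}
If $M$ satisfies $(H_{j+1})$ and $\fg_j=\fg_{j+1}$ for some $j\ge0$,
then $M$ is locally homogeneous.
\end{theorem}

We can now state the answer to the problem.

\begin{theorem}\label{main}
Put $k(3)=1$, $k(4)=2$, and $k(n)=n-3$ for $n\ge5$.
\begin{itemize}
\item[(a)] A Riemannian manifold of dimension $n\ge3$ which is curvature
homogeneous up to order $k(n)$ is locally homogeneous.
\item[(b)] For each $n\ge3$ there is a complete Riemannian $n$-manifold
which is curvature homogeneous up to order $k(n)-1$ and is not locally
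homogeneous.
\item[(c)] For $n\ge5$, the largest Singer invariant of a locally
homogeneous Riemannian $n$-manifold is $n-4$.
\end{itemize}
\end{theorem}

For $n=3$, part (b) is provided by \cite{Takagi,Sekigawa75}. Everything
else is proved below, including the known cases $n=3,4$ of (a), which
cost only a few lines. Step 1 shows that the commutator algebras of the
$\fg_j$ have to decrease. Step 2 lists the semisimple algebras which
leave room for a long chain. Step 3 excludes these and completes the
upper bounds. Step 4 contains the examples.

\medskip
\noindent\textbf{Step 1: Abelian quotients stop the chain.}

Suppose that $M$ satisfies $(H_k)$. The components of
$R,\dots,\nabla^kR$ define a smooth equivariant map from the orthonormal
frame bundle onto a single $O(n)$-orbit. So the adapted frames form a
smooth principal subbundle, and we work in a local section of it. The
components of $\nabla^jR$ are then constant, which gives
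\begin{equation}\label{next}
 R_{j+1}(v)=\omega(v)\cdot R_j\qquad(v\in V,\ 0\le j<k).
\end{equation}
In particular, for $j<k$ the part of $\omega$ orthogonal to $\fg_j$ is
constant. If $\omega$ takes values in $\fg_0$, then $\nabla R=0$ and all
$\fg_j$ coincide.

Let $\Gamma:V\to\so(n)$ be the value of $\omega$ at one point.

\begin{lemma}\label{key}
Let $0\le j\le k-2$ and $Y\in\fg_{j+1}$. Put
\begin{equation*}
 \varphi(v):=(Y\cdot\Gamma)(v)=[Y,\Gamma(v)]-\Gamma(Yv),\qquad
 Q:=(R_1,\dots,R_{j+1}).
\end{equation*}
\begin{enumerate}
\item[(1)] We have $\varphi(V)\subset\fg_j$, and
$(\varphi(v)\cdot Q)(w)$ is symmetric in $v$ and $w$.
\item[(2)] Suppose that a subalgebra $\fh\subset\so(n)$ contains
$\fg_{j+1}$ and $\varphi(V)$, and that $[\fh,\fh]\subset\fg_{j+1}$. Then
$Y\in\fg_{j+2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Regard $P:=(R_0,\dots,R_j)$ as a vector in a direct sum $E$ of tensor
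spaces. Then $Q\in V^*\otimes E$ and
$Z:=(R_2,\dots,R_{j+2})\in V^*\otimes V^*\otimes E$. By \eqref{next},
\begin{equation*}
 Q(v)=\Gamma(v)\cdot P,\qquad Z(v,w)=(\Gamma(v)\cdot Q)(w).
\end{equation*}
Apply $Y$ to these equations. Since $Y$ annihilates $P$ and $Q$, we get
$\varphi(v)\cdot P=0$, and for $D:=Y\cdot Z$ we get
\begin{equation*}
 D(v,w)=(\varphi(v)\cdot Q)(w).
\end{equation*}
By the Ricci identity, $Z(v,w)-Z(w,v)=R_0(v,w)\cdot P$, where
$R_0(v,w)\in\so(n)$ is the curvature endomorphism. The right hand side,
as a tensor, is annihilated by $Y$. Hence $D$ is symmetric. This proves
(1).

For (2) we have to show $D=0$. Let $\fm$ be the orthogonal complement of
$\fg_{j+1}$ in $\fh$. It is orthogonal to $[\fh,\fh]$, and therefore
central in $\fh$. Let $\pi:\so(n)\to\fm$ be the orthogonal projection.
As $Y$ commutes with $\fm$, we have $\pi[Y,\Gamma(v)]=0$. With
$X:=-\pi\circ\Gamma$ it follows that
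\begin{equation*}
 D(v,\cdot)=\pi(\varphi(v))\cdot Q=X(Yv)\cdot Q .
\end{equation*}
This element of $V^*\otimes E$ is annihilated by $Y$, because $Y$
commutes with $X(Yv)$ and annihilates $Q$. In other words,
$D(v,Yw)=Y\cdot(D(v,w))$. Using the symmetry of $D$ we obtain
\begin{equation*}
 D(Yv,w)=D(w,Yv)=Y\cdot(D(w,v))=D(v,Yw).
\end{equation*}
Define $\hat Y$ on $V^*\otimes E$ by $(\hat Y\tau)(w)=\tau(Yw)$. Fix
$v$, and let $X_1$ and $X_2$ be the operators by which $X(Yv)$ and
$X(Y^2v)$ act on $V^*\otimes E$. The last equation says
$X_2Q=\hat YX_1Q$. The three operators $X_1$, $X_2$, $\hat Y$ are
skew-symmetric and commute, so their product is skew-symmetric. Thus
\begin{equation*}
 \abs{X_2Q}^2=\langle X_2Q,\hat YX_1Q\rangle
 =-\langle Q,X_2\hat YX_1Q\rangle=0 .
\end{equation*}
So $X(Y^2v)\cdot Q=0$ for all $v$. Since $Y$ is skew-symmetric, $Y$ and
$Y^2$ have the same image. Hence $D=0$.
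\end{proof}

Taking $\fh=\fg_j$ gives:

\begin{corollary}\label{stop}
If $0\le j\le k-2$ and $[\fg_j,\fg_j]\subset\fg_{j+1}$, then
$\fg_{j+1}=\fg_{j+2}=\dots=\fg_k$. Consequently, if
$\fg_{k-1}\ne\fg_k$, then the semisimple algebras $[\fg_j,\fg_j]$,
$0\le j\le k-1$, form a strictly decreasing chain.
\end{corollary}

\medskip
\noindent\textbf{Step 2: Chains of semisimple algebras.}

All Lie algebras in this step are compact, and $0$ counts as semisimple.
For a simple algebra $\fs$ put $\varepsilon(\fs)=2$ in types $A_r$
($r\ge2$) and $D_r$ ($r\ge4$), put $\varepsilon(\fs)=0$ in type $F_4$,
and put $\varepsilon(\fs)=1$ otherwise. Extend $\varepsilon$ additively
to semisimple algebras, and define
\begin{equation*}
 \ell(\fs):=2\rk\fs-\varepsilon(\fs)\ge0 .
\end{equation*}
Then $\ell(\so(p))=p-2$ and $\ell(\su(p))=2p-4$ for $p\ge3$, and
$\ell(\syp(p))=2p-1$ for $p\ge1$.

\begin{lemma}\label{monotone}
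If $\fh\subsetneq\fs$ are semisimple, then $\ell(\fh)<\ell(\fs)$.
\end{lemma}

\begin{proof}
We use induction on $\dim\fs$. If $\fs=\fs_1\oplus\fs_2$ with non-zero
ideals, then $\fh$ is isomorphic to the sum of $\fh\cap\fs_1$ and the
projection of $\fh$ to $\fs_2$. At least one of these is a proper
subalgebra of the respective ideal, and the claim follows.

Let $\fs$ be simple of rank $r$. By induction we may assume that $\fh$
is maximal among the proper semisimple subalgebras. We have
\begin{equation*}
 \ell(\fs)-\ell(\fh)=2(r-\rk\fh)+\varepsilon(\fh)-\varepsilon(\fs).
\end{equation*}
For $\rk\fh<r$ this is positive unless $\rk\fh=r-1$,
$\varepsilon(\fh)=0$ and $\varepsilon(\fs)=2$. In that case $\fh$ is a
sum of $m\ge1$ copies of $F_4$, and $\fs$ has a faithful complex
representation of dimension at most $2r=8m+2$. This is impossible, since
a faithful representation of $\fh$ has dimension at least $26m$.

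If $\rk\fh=r$, every subalgebra containing $\fh$ is semisimple, so $\fh$
is a maximal subalgebra. By Borel and de Siebenthal \cite{BdS} there is
no such $\fh$ in type $A_r$, and the other possibilities are
\begin{equation*}
\begin{array}{ll}
 B_r:\ D_pB_{r-p}\ (2\le p\le r), &
 F_4:\ B_4,\ C_3A_1,\ A_2A_2,\\
 C_r:\ C_pC_{r-p}\ (1\le p<r), &
 E_6:\ A_5A_1,\ A_2A_2A_2,\\
 D_r:\ D_pD_{r-p}\ (2\le p\le r-2),\quad &
 E_7:\ A_7,\ D_6A_1,\ A_5A_2,\\
 G_2:\ A_2,\ A_1A_1, &
 E_8:\ D_8,\ A_8,\ E_7A_1,\ E_6A_2,\ A_4A_4 .
\end{array}
\end{equation*}
Here $D_2=A_1A_1$ and $D_3=A_3$ both have $\varepsilon=2$. In each case
$\varepsilon(\fh)>\varepsilon(\fs)$.
\end{proof}

\begin{lemma}\label{list}
Let $n\ge5$ and let $\fs\subset\so(n)$ be semisimple with
$\ell(\fs)\ge n-4$. Up to conjugation in $O(n)$, one of the following
holds.
\begin{enumerate}
\item[(1)] $\fs$ contains the standard $\so(n-2)$.
\item[(2)] $\fs=\so(p)\oplus\so(q)$ with $p+q=n$ and $p,q\ge3$.
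\item[(3)] $\fs$ is the algebra of $G_2$ in $\so(7)$, or
$\spin(7)\subset\so(8)$, or $\spin(7)\subset\so(8)\subset\so(9)$.
\item[(4)] $\fs=\su(m)\subset\so(2m)$ with $m\ge3$, or
$\fs=\syp(2)\oplus\syp(1)\subset\so(8)$.
\item[(5)] $n=5$, and $\fs\cong\so(3)$ acts irreducibly.
\item[(6)] $n=5$ and $\fs=\su(2)\subset\so(4)\subset\so(5)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Decompose $V$ into irreducible summands $W$, let $\fs_W$ be the image of
$\fs$ in $\so(W)$, and call $\dim W-\ell(\fs_W)$ the excess of $W$. By
Lemma \ref{monotone}, $\ell(\fs)\le\sum\ell(\fs_W)$, with equality only
if $\fs=\bigoplus\fs_W$. So the excesses add up to at most $4$. A
trivial summand has excess $1$. A non-trivial one has dimension at least
$3$ and excess at least $2$, with equality only if $\fs_W=\so(W)$. Two
non-trivial summands therefore give (2). A single non-trivial summand of
excess $2$ gives (1). It remains to find the irreducible $W$ of excess
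$3$ or $4$.

If $\fs_W$ is simple, we need the real irreducible representations of
dimension at most $\ell(\fs_W)+4\le2\rk\fs_W+4$. These are read off from
the dimensions of the smallest representations of the simple algebras.
Apart from those with image $\so(W)$, they are $\su(2)$ on $\reals^4$
and $\spin(7)$ on $\reals^8$, of excess $3$, and $\so(3)$ on $\reals^5$,
$\su(m)$ on $\complexs^m$ ($m\ge3$) and $G_2$ on $\reals^7$, of
excess~$4$.

If $\fs_W$ is not simple, then either $W\otimes\complexs$ is the tensor
product of two orthogonal or of two symplectic representations, or $W$
is itself a complex tensor product. Accordingly, $\fs_W$ is contained in
one of
\begin{equation*}
\begin{array}{lll}
 \so(p)\oplus\so(q),& \dim W=pq,& p,q\ge3,\\
 \syp(p)\oplus\syp(q),& \dim W=4pq,& p\ge q\ge1,\\
 \su(p)\oplus\su(q),& \dim W=2pq,& p,q\ge2 .
\end{array}
\end{equation*}
By Lemma \ref{monotone}, the excess is at least $pq-p-q+4\ge7$ in the
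first case and at least $2pq-2p-2q+6\ge6$ in the third. In the second
case it is at least $4pq-2p-2q+2$. This leaves only $\so(4)$, of excess
$2$, and the whole of $\syp(2)\oplus\syp(1)$, of excess $4$.
\end{proof}

\medskip
\noindent\textbf{Step 3: Proof of Theorem \ref{main}(a).}

\begin{proposition}\label{large}
Let $n\ge5$, let $M$ satisfy $(H_2)$, and suppose that
$\fs=[\fg_0,\fg_0]$ is one of the algebras of Lemma \ref{list}. Then
$\fg_1=\fg_2$.
\end{proposition}

We go through the six cases, always in an adapted frame field. In the
first two the curvature turns out to be diagonal, that is,
$\Omega_{AB}=K_{AB}\theta^A\theta^B$ with constants $K_{AB}$. Then
\eqref{bianchi} becomes
\begin{equation}\label{diag}
 \sum_{C\ne A,B}\bigl((K_{CB}-K_{AB})\,\omega_{AC}\theta^C\theta^B
 +(K_{AC}-K_{AB})\,\omega_{BC}\theta^A\theta^C\bigr)=0
\end{equation}
for $A\ne B$. Moreover, for $Y\in\so(n)$ and distinct $A,B,C$,
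\begin{equation}\label{detect}
 (Y\cdot R_0)(e_A,e_C,e_B,e_C)=\pm(K_{AC}-K_{BC})Y_{AB},
\end{equation}
with a sign depending only on the convention for $R$. So if
$K_{AC}\ne K_{BC}$ for some $C$, then $Y_{AB}=0$ for all $Y\in\fg_0$,
and $\omega_{AB}$ is constant by \eqref{next}.

\begin{lemma}\label{wedge}
Split a coframe into forms $\theta^i$, at least three in number, and
forms $\theta^\alpha$. A $2$-form $\eta$ with $\eta\theta^i=0$ for all
$i$ is zero. If $\eta_i$ are $2$-forms in the ideal generated by the
$\theta^\alpha$, and $\eta_i\theta^j=\eta_j\theta^i$ for all $i,j$, then
all $\eta_i$ are zero.
\end{lemma}

\begin{proof}
The first statement is clear. In the second, $\eta_i\theta^i\theta^j=0$
for all $j$. So the $3$-form $\eta_i\theta^i$ is divisible by every
$\theta^j$. As it also lies in the ideal, it vanishes. Hence
$\eta_i=\gamma_i\theta^i$ with $\gamma_i$ in the span of the
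$\theta^\alpha$. Now $\gamma_i=-\gamma_j$ for all $i\ne j$, which forces
$\gamma_i=0$.
\end{proof}

\begin{lemma}\label{case1}
In case (1) of Lemma \ref{list} we have $\fg_0=\fg_1$.
\end{lemma}

\begin{proof}
Let $\so(n-2)$ act on the span $W$ of the $e_i$, $3\le i\le n$. Greek
indices take the values $1,2$. The invariant bilinear forms on $W$ are
the multiples of the metric, and there is no non-zero invariant linear
form. An invariant trilinear form is zero or, if $n=5$, a multiple of
the volume form. The first Bianchi identity excludes the latter as a
component of $R_0$. Finally, $SO(n-2)$ is transitive on the planes in
$W$. After a rotation of $e_1,e_2$, the curvature is therefore diagonal,
with
\begin{equation*}
 K_{ij}=c,\qquad K_{\alpha i}=c+b_\alpha,\qquad K_{12}=c+a .
\end{equation*}
Write down \eqref{diag} for the pairs $(i,j)$, $(\alpha,i)$ and $(1,2)$,
and apply Lemma \ref{wedge} to the first of these equations. With
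$\{\alpha,\beta\}=\{1,2\}$ we get
\begin{gather}
 b_1\omega_{1i}\theta^1+b_2\omega_{2i}\theta^2=0,\label{e1}\\
 \Bigl((b_\beta-b_\alpha)\omega_{\alpha\beta}\theta^\beta
 -b_\alpha\sum_j\omega_{\alpha j}\theta^j\Bigr)\theta^i
 +(a-b_\alpha)\omega_{i\beta}\theta^\alpha\theta^\beta=0,\label{e2}\\
 \sum_i\bigl((b_2-a)\omega_{1i}\theta^i\theta^2
 +(b_1-a)\omega_{2i}\theta^1\theta^i\bigr)=0 .\label{e3}
\end{gather}

\emph{Suppose $b_1b_2\ne0$.} By \eqref{e1} and Cartan's lemma, the
$\omega_{\alpha i}$ are combinations of $\theta^1$ and $\theta^2$. The
last term of \eqref{e2} drops out, and Lemma \ref{wedge} gives
\begin{equation*}
 b_\alpha\sum_j\omega_{\alpha j}\theta^j
 =(b_\beta-b_\alpha)\omega_{\alpha\beta}\theta^\beta .
\end{equation*}
If $b_1=b_2$, then $\omega_{\alpha j}=0$. So $\omega$ has values in
$\so(2)\oplus\so(n-2)\subset\fg_0$, and $\nabla R=0$. If $b_1\ne b_2$,
put $p_\alpha=(b_1-b_2)/b_\alpha$. Comparing coefficients, we find
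functions $w_j$ with
\begin{equation*}
 \omega_{12}=w:=\sum_jw_j\theta^j,\qquad
 \omega_{1j}=p_1w_j\theta^2,\qquad \omega_{2j}=p_2w_j\theta^1 .
\end{equation*}
Then $d\theta^2=(1+p_2)w\theta^1$. As $p_1(1+p_2)=p_2$, we obtain
$\Omega_{1j}\equiv2p_2w_j\,w\theta^1$ modulo $\theta^2$. Hence
$2p_2w_jw_i=-(c+b_1)\delta_{ij}$. The left hand side has rank at most
one, so $w=0$. Again $\nabla R=0$.

\emph{Suppose $b_1=b_2=0$.} If $a=0$, the curvature is constant, so let
$a\ne0$. By \eqref{e2} and \eqref{e3},
$\omega_{\alpha i}=\sum_\gamma C^i_{\alpha\gamma}\theta^\gamma$ with
trace free $2\times2$ matrices $C^i$. These are constant by
\eqref{detect}. Computing $\sum_\alpha\Omega_{\alpha i}(e_j,e_\alpha)$
from the structure equations gives
\begin{equation*}
 \tr(C^iC^j)=-2c\,\delta_{ij},
\end{equation*}
since the terms containing $\omega_{12}$ form the trace of a commutator,
and those containing $\omega_{li}$ are multiples of $\tr C^l$. The trace
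form on $\mathfrak{sl}_2(\reals)$ has signature $(2,1)$, and there are
at least three indices $i$. So $c=0$, and the $C^i$ are multiples of one
nilpotent matrix. After a constant rotation of $e_1,e_2$ we have
$\omega_{1i}=0$ and $\omega_{2i}=x_i\theta^1$ with a constant vector
$x$.

Assume $x\ne0$. Then $0=\Omega_{1i}=x_i\omega_{12}\theta^1$ gives
$\omega_{12}=s\theta^1$ for a function $s$. Next,
$0=\sum_ix_i\Omega_{2i}=-s\abs{x}^2\theta^1\theta^2$ gives $s=0$. Now
$\Omega_{12}=0$, which contradicts $c+a\ne0$. So $x=0$ and $\nabla R=0$.

\emph{Suppose that exactly one $b_\alpha$ vanishes}, say $b_2=0\ne b_1$.
By \eqref{e1}, each $\omega_{1i}$ is a multiple of $\theta^1$. Equation
\eqref{e2} for $\alpha=2$ then shows $\omega_{12}=s\theta^1$. Equation
\eqref{e2} for $\alpha=1$, taken modulo $\theta^2$, shows
$\omega_{1i}=0$. What is left of that equation is
\begin{equation*}
 \bigl((b_1-a)\omega_{2i}-b_1s\,\theta^i\bigr)\theta^1\theta^2=0 .
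\end{equation*}
If $a=b_1$, then $s=0$. So $\omega$ has values in the algebra $\so(n-1)$
fixing $e_1$, which lies in $\fg_0$, and $\nabla R=0$. Let $a\ne b_1$.
Using \eqref{e3} as well, we get
\begin{equation*}
 \omega_{12}=s\theta^1,\qquad\omega_{1i}=0,\qquad
 \omega_{2i}=h\theta^i+x_i\theta^1 .
\end{equation*}
By \eqref{detect}, $\fg_0=\so(n-2)$, and $s$, $h$, $x_i$ are constants.
If $x=0$, the part of $\omega$ orthogonal to $\fg_0$ is
$\fg_0$-invariant, so $\fg_0=\fg_1$.

Assume $x\ne0$. We may take $x=x_3e_3$. The structure equations give
\begin{equation*}
 \Omega_{1i}=sh\,\theta^1\theta^i,\qquad
 \Omega_{2i}=-h^2\theta^2\theta^i+(h-s)x_i\theta^1\theta^2
 +x_3\omega_{i3}\theta^1 .
\end{equation*}
Hence $c=-h^2$ and $b_1=h(s+h)$, so that $h\ne0$. Also
$\omega_{3i}=z_i\theta^1$ for $i>3$. By \eqref{next} and \eqref{detect},
$x_i$ is a fixed non-zero multiple of $R_1(e_1)(e_2,e_1,e_i,e_1)$.
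Therefore $\fg_1$ annihilates $e_3$. Since $M$ satisfies $(H_2)$, it
follows that the $z_i$ are constant. For $i>3$ we now find
\begin{equation*}
 \Omega_{3i}=-h^2\theta^3\theta^i
 +\theta^1\Bigl(\sum_{j>3}z_j\omega_{ji}-sz_i\theta^2-hx_3\theta^i\Bigr).
\end{equation*}
So the expression in parentheses is a multiple of $\theta^1$.
Multiplying it by $z_i$ and summing over $i$ removes the $\omega_{ji}$
and shows $z=0$. But then $hx_3\theta^i$ is a multiple of $\theta^1$, a
contradiction.
\end{proof}

\begin{lemma}\label{case2}
In cases (2)--(5) of Lemma \ref{list} we have $\fg_0=\fg_1$.
\end{lemma}

\begin{proof}
(2) Use indices $i,j$ for the first block and $\alpha,\beta$ for the
second. By invariance the curvature is diagonal, with $K_{i\alpha}=c$,
$K_{ij}=c+a_1$ and $K_{\alpha\beta}=c+a_2$. It is not constant, so we
may assume $a_1\ne0$. Equation \eqref{diag} for $(i,j)$ and Lemma
\ref{wedge} give $\sum_\alpha\omega_{i\alpha}\theta^\alpha=0$. With
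this, \eqref{diag} for $(\alpha,i)$ gives
$\sum_j\omega_{\alpha j}\theta^j=0$. By Cartan's lemma,
$\omega_{i\alpha}$ is a combination of the $\theta^\beta$ and also of
the $\theta^j$. So it vanishes, and $\nabla R=0$.

(3) The groups $G_2$ and $Spin(7)$ are transitive on the planes in
$\reals^7$ and $\reals^8$, respectively. So for $n=7,8$ the curvature
would be constant. For $n=9$, note that $Spin(7)$ is irreducible on
$\reals^8$ and contains $-1$. Hence $R_0$ would be $\so(8)$-invariant.
These algebras therefore do not occur as $[\fg_0,\fg_0]$.

(4) The group $Sp(2)Sp(1)$ is transitive on the unit sphere. So the
eigenvalues of the Jacobi operator $R(\cdot,v)v$ are the same for all
unit vectors $v\in TM$. By Nikolayevsky \cite{Nikolayevsky}, an
$8$-manifold with this property is flat or locally symmetric of rank
one.

For $\su(m)$, decompose $R_0$ into its components of type $(p,4-p)$.
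Invariance under the center of $SU(m)$ leaves only $p=2$ and, if $m=4$,
also $p=0,4$. In the latter case the component is a multiple of the
complex volume form or its conjugate, and vanishes by the first Bianchi
identity. So $R_0$ is $U(m)$-invariant, and hence a linear combination
of the curvature tensors of $S^{2m}$ and $\complexs P^m$. The adapted
frame field provides a local almost Hermitian structure. By Tricerri and
Vanhecke \cite[Theorem 12.7]{TV81}, a connected almost Hermitian
manifold of dimension at least $6$ with curvature of this form is a real
or complex space form. So $\nabla R=0$.

(5) We have $\so(5)=\fs\oplus\fm$ with $\fm$ irreducible of dimension
$7$. Choose a basis $E_1,E_2,E_3$ of $\fs$ with $[E_1,E_2]=E_3$ and
cyclically. Put $\sigma_a=\frac12\sum(E_a)_{AB}\theta^A\theta^B$ and
$D_a=\ad E_a|_\fm$. Then $-\sum E_a^2=6$, $-\sum D_a^2=12$ and
$\langle\sigma_a,\sigma_b\rangle=5\delta_{ab}$. By Schur's lemma,
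$\Omega$ is the sum of a form of constant curvature and a non-zero
multiple of $\sum E_a\sigma_a$. Let $T\in V\otimes\fm$ be the
$\fm$-part of $\omega$. The $\fm$-part of \eqref{bianchi} reads
$\sum_a\sigma_a\,D_aT=0$.

For $2$-forms $\sigma,\tau$ and $1$-forms $\xi,\eta$ one has
\begin{equation*}
 \langle\sigma\xi,\tau\eta\rangle
 =\langle\sigma,\tau\rangle\langle\xi,\eta\rangle
 -\langle\iota_\eta\sigma,\iota_\xi\tau\rangle .
\end{equation*}
With $X=\sum E_a\otimes D_a$ this yields
\begin{equation*}
 0=60\abs{T}^2-\sum_{a,b}\langle T,(E_aE_b\otimes D_bD_a)T\rangle
 =\langle T,(60-X^2+X)T\rangle .
\end{equation*}
The space $V\otimes\fm$ is the sum of the irreducible representations of
dimension $2j+1$, $1\le j\le5$. Comparing Casimir operators, $X$ acts on
them by $9-j(j+1)/2$, that is, by $8,6,3,-1,-6$. So $60-X^2+X$ has the
eigenvalues $4,30,54,58,18$. Hence $T=0$ and $\nabla R=0$.
\end{proof}

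\begin{lemma}\label{case6}
In case (6) of Lemma \ref{list} we have $\fg_1=\fg_2$.
\end{lemma}

\begin{proof}
Write $V=\reals e_0\oplus H$ and $\so(H)=\fs\oplus\fj$, where $\fj$ is
spanned by anticommuting complex structures $J_1,J_2,J_3$. The algebra
$\End(H)$ is the tensor product of the two commuting quaternion algebras
$\reals\oplus\fs$ and $\reals\oplus\fj$. As $\fg_0$ normalizes $\fs$, we
may assume $\fg_0=\fs$ or $\fg_0=\fs\oplus\reals J_3$. We may also
assume $\fg_1\ne0$ and, by Corollary \ref{stop},
$\fs\not\subset\fg_1$.

Let $T$ be the part of $\Gamma$ orthogonal to $\fg_0$. The map
$Y\mapsto Y\cdot R_0$ is injective on $\fg_0^\perp$ and
$\fg_0$-equivariant. So $\fg_1$ is the annihilator of $T$ in $\fg_0$,
and Lemma \ref{key}(1) for $j=0$ holds with $T$ in place of $Q$. The
tensor $T$ consists of four parts: the endomorphism
$S:w\mapsto T(w)e_0$ of $H$, the vector $u=T(e_0)e_0\in H$, the
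$\fj$-part $\alpha$ of $T|_H$, and the $\fj$-part of $T(e_0)$. The last
part is $\fs$-invariant, while $T$ is not.

We claim that $u=0$, $\alpha=0$ and
\begin{equation}\label{claim}
 S=q_0+q_1I,
\end{equation}
where $I\in\fs$ is a complex structure and
$q_0,q_1\in\reals\oplus\fj$ commute with $\fg_0$.

Grant this for the moment. Then $q_1\ne0$, so $q_1$ is invertible.
Extend $S$ and $I$ by zero on $e_0$. Let $Y\in\fg_1$, and let $\varphi$
be as in Lemma \ref{key}. By part (1) of that lemma,
$[\varphi(v),S]w=q_1[\varphi(v),I]w$ is symmetric in $v,w$. So the
trilinear form $\langle[\varphi(v),I]w,w'\rangle$ is symmetric in $v,w$
and skew in $w,w'$, and hence zero. Thus $\varphi(V)$ lies in the
centralizer $\fh$ of $I$ in $\fg_0$. This algebra is abelian, and it
contains $\fg_1$ by \eqref{claim}. Lemma \ref{key}(2) gives
$Y\in\fg_2$, as required.

If $\fg_0=\fs$, the claim is easy. In this case $\fg_1=\reals I$ for a
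complex structure $I$. The element $\exp(\pi I)$ fixes $T$, acts as $-1$
on $H$, and acts trivially on $\fj$. So $u=0$ and $\alpha=0$. Since $S$
commutes with $I$, it has the form \eqref{claim}.

Now let $\fg_0=\fs\oplus\reals J_3$. Let $i,j$ index a basis of $H$, and
put $\sigma_a=\frac12\sum(J_a)_{ij}\theta^i\theta^j$. By the first
Bianchi identity, the curvature operator has the same trace on $\fs$ and
on $\fj$. Together with $\fg_0$-invariance this gives
\begin{equation*}
 \Omega_{i0}=(c+b)\theta^i\theta^0,\qquad
 \Omega_{ij}=c\,\theta^i\theta^j+\Psi_{ij},\qquad
 \Psi=\sum_a\lambda_aJ_a\sigma_a,
\end{equation*}
where $(\lambda_1,\lambda_2,\lambda_3)=(\lambda,\lambda,-2\lambda)$.
Here $\lambda\ne0$, because $\fj\not\subset\fg_0$. With
$\omega_H=(\omega_{ij})$, the identity \eqref{bianchi} becomes
\begin{gather}
 \sum_j\omega_{j0}(\Psi_{ij}-b\,\theta^i\theta^j)=0,\label{f1}\\
 (d\Psi+[\omega_H,\Psi])_{ij}
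 =b(\omega_{i0}\theta^j-\omega_{j0}\theta^i)\theta^0 .\label{f2}
\end{gather}
We evaluate these at our point, where
$\omega_{j0}=(S\theta)_j+u_j\theta^0$.

Take the terms of \eqref{f1} containing $\theta^0$, multiply by
$(J_1u)_i$ and sum over $i$. The result is that
$\lambda\abs{u}^2\sigma_1$ is a product of two $1$-forms. So $u=0$.

The form $\frac12\sum J_a\sigma_a$ is the $\fj$-part of
$(\theta^i\theta^j)$, and is therefore annihilated by
$d+[\omega_H,\cdot\,]$ modulo $\theta^0$. By \eqref{f2}, the same holds
for $J_3\sigma_3$. The components along $J_1$ and $J_2$ give
$[\alpha,J_3]\sigma_3=0$ on $H$. As $\sigma_3$ is non-degenerate and
$\alpha$ has values in the span of $J_1,J_2$, we get $\alpha=0$. In
particular, $S$ does not commute with $\fs$.

If $b\ne0$, the $\fs$-part of \eqref{f2} says $S^{\top}Y+YS=0$ for all
$Y\in\fs$. Then $S$ commutes with $Y^{-1}Y'$ for all non-zero
$Y,Y'\in\fs$, and hence with $\fs$. So $b=0$. Multiplying \eqref{f1} by
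$\theta^l$ and using that the $\sigma_a$ are self-dual for one
orientation of $H$, we now obtain $\sum_a\lambda_aJ_aSJ_a=0$. Write
$S=S_0+\sum_aJ_aS_a$ with $S_0,S_a\in\reals\oplus\fs$. The equation
becomes $-2\sum_a\lambda_aJ_aS_a=0$. So $S=S_0$, which is \eqref{claim}
with real $q_0,q_1$.
\end{proof}

The last three lemmas and Corollary \ref{stop} prove Proposition
\ref{large}. We can now deduce Theorem \ref{main}(a).

Let $n\ge5$ and let $M$ satisfy $(H_{n-3})$. We claim that
\begin{equation}\label{final}
 \fg_{n-4}=\fg_{n-3}.
\end{equation}
If not, Corollary \ref{stop} gives a strictly decreasing chain of $n-3$
semisimple algebras starting with $[\fg_0,\fg_0]$. By Lemma
\ref{monotone}, $\ell([\fg_0,\fg_0])\ge n-4$. Lemma \ref{list} and
Proposition \ref{large} give $\fg_1=\fg_2$. By Corollary \ref{stop},
\eqref{final} holds after all. Theorem \ref{singer} now proves (a) for
$n\ge5$. Equation \eqref{final} is also the upper bound in (c).

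If $n=4$ and $M$ satisfies $(H_2)$, then so does $M\times\reals$. The
algebras $\fg_j$ of $M$ are the intersections of those of
$M\times\reals$ with $\so(4)$. So $\fg_1=\fg_2$ by \eqref{final}, and
Theorem \ref{singer} applies.

Finally, let $n=3$ and let $M$ satisfy $(H_1)$. We may assume
$\fg_0\ne\fg_1$. Then the curvature is diagonal with
$K_{13}=K_{23}\ne K_{12}$, and $\fg_0$ is spanned by the generator $E$
of the rotations of $e_1,e_2$. By \eqref{diag} and \eqref{detect},
$\omega_{\alpha3}=(C\theta)_\alpha$ for a constant $2\times2$ matrix
$C$, where $\alpha=1,2$ and $\theta=(\theta^1,\theta^2)$. Since
$E\notin\fg_1$, the symmetric trace free matrix $[E,C]$ is non-zero,
hence invertible. Up to a constant form,
$\Omega_{\alpha3}=\pm\omega_{12}([E,C]\theta)_\alpha$. So $\omega_{12}$
is constant, too. The metric is therefore locally a left invariant
metric on a Lie group.

\medskip
\noindent\textbf{Step 4: Proof of Theorem \ref{main}(b) and (c).}

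Let $n\ge4$ and $m=n-1$. We consider geodesic collars of a flat
hypersurface and prescribe the second fundamental forms of the parallel
hypersurfaces. Given a smooth curve $S(t)$ of symmetric $m\times m$
matrices, solve $a'=Sa$ with $a(0)=1$. On $\reals\times\reals^m$ put
\begin{equation}\label{collar}
 g=dt^2+\abs{a(t)\,dx}^2,\qquad
 \theta^0=dt,\qquad \theta^i=(a(t)\,dx)_i .
\end{equation}
This metric is complete. Indeed, $t$ is bounded on bounded sets, and $g$
is uniformly equivalent to the Euclidean metric where $t$ is bounded.
The next lemma is the exact form, in this situation, of the relations
used in \cite[Section 2, Step 4]{Schick}.

\begin{lemma}\label{sync}
The frame dual to \eqref{collar} is parallel along the $t$-lines. In
this frame,
\begin{equation*}
 \nabla^jR=L_j(S^{(j+1)})+P_j(S,S',\dots,S^{(j)})\qquad(j\ge0),
\end{equation*}
where $L_j$ is an injective linear map and $P_j$ is a polynomial map.
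Both are $O(m)$-equivariant and depend only on $j$ and $m$.
\end{lemma}

\begin{proof}
We have $d\theta^0=0$ and $d\theta^i=\theta^0(S\theta)_i$. Since $S$ is
symmetric, the connection forms are $\omega_{i0}=(S\theta)_i$ and
$\omega_{ij}=0$. So the frame is parallel along the $t$-lines, and
\begin{equation*}
 \Omega_{i0}=\theta^0\bigl((S'+S^2)\theta\bigr)_i,\qquad
 \Omega_{ij}=-(S\theta)_i(S\theta)_j .
\end{equation*}
This is the statement for $j=0$. If the components of a tensor $\tau$
depend only on $t$, then $\nabla_{e_0}\tau=\tau'$ and
$\nabla_{e_i}\tau=\omega(e_i)\cdot\tau$, and $\omega(e_i)$ is linear in
$S$. The lemma follows by induction, with $L_{j+1}=\theta^0\otimes L_j$.
\end{proof}

We let $S$ have one simple eigenvalue, whose eigenvector moves along a
Frenet curve. Let $\kappa=(\kappa_1,\dots,\kappa_{m-2})$ be positive
constants, and let $\kappa_{m-1}=f(t)$ be a positive smooth function.
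Define matrices $S_0$ and $F(t)$ by
\begin{equation}\label{frenet}
 S_0=1-m\,e_1e_1^{\top},\qquad
 Fe_i=\kappa_ie_{i+1}-\kappa_{i-1}e_{i-1}\qquad(\kappa_0=\kappa_m=0).
\end{equation}
Then $F$ is skew-symmetric. Solve $U'=UF$ with $U(0)=1$, and put
$S=US_0U^{-1}$. We write $g_{\kappa,f}$ for the resulting metric
\eqref{collar}. In terms of $\Phi=U^{-1}a$,
\begin{equation}\label{metric}
 g_{\kappa,f}=dt^2+\abs{\Phi(t)\,dx}^2,\qquad
 \Phi'=(S_0-F)\Phi,\qquad\Phi(0)=1 .
\end{equation}

\begin{proposition}\label{examples}
The metric $g_{\kappa,f}$ satisfies $(H_{n-4})$, with tensors
$R_0,\dots,R_{n-4}$ which depend on $\kappa$ but not on $f$. There are
constants $c_0$ and $c_1>0$, depending only on $\kappa$, with
\begin{equation}\label{norm}
 \abs{\nabla^{n-3}R}^2=c_0+c_1f(t)^2 .
\end{equation}
The metric is homogeneous if $f$ is constant. Otherwise it is not
locally homogeneous.
\end{proposition}

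\begin{proof}
Rotate the synchronous frame by $U(t)$. By the equivariance in Lemma
\ref{sync}, the new components of $\nabla^jR$ are obtained by replacing
each $S^{(i)}$ with $S_i:=U^{-1}S^{(i)}U$. Put $\xi=Ue_1$ and
$\xi_i=U^{-1}\xi^{(i)}$. Then $\xi_0=e_1$,
$\xi_{i+1}=\xi_i'+F\xi_i$, and
\begin{equation*}
 S_i=-m\sum_{l=0}^i\binom{i}{l}\xi_l\,\xi_{i-l}^{\top}\qquad(i\ge1).
\end{equation*}
The vectors $Fe_1,\dots,Fe_{m-2}$ do not involve $f$. By induction, for
$i\le m-2$ the vector $\xi_i$ is constant, depends only on $\kappa$, and
lies in the span of $e_1,\dots,e_{i+1}$. Its $e_{i+1}$-coefficient is
$\kappa_1\cdots\kappa_i$. So $S_0,\dots,S_{m-2}$ are constant and
independent of $f$. The same then holds for $\nabla^jR$ if
$j\le m-3=n-4$.

At the next order we get
\begin{equation*}
 S_{m-1}=C-m\,\kappa_1\cdots\kappa_{m-2}\,f(t)\,
 (e_1e_m^{\top}+e_me_1^{\top}),
\end{equation*}
where $C$ depends only on $\kappa$ and has zero last row and column.
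Hence $\nabla^{n-3}R=\tau_0+f\tau_1$ with constant tensors $\tau_0$ and
$\tau_1\ne0$. The reflection in $e_m^\perp$ fixes $\tau_0$ and reverses
$\tau_1$, so the two are orthogonal. This proves \eqref{norm}, which
excludes local homogeneity unless $f$ is constant.

If $f$ is constant, then $\Phi$ is a one-parameter group, and the maps
$(t,x)\mapsto(t+s,\Phi(-s)x+y)$ form a transitive group of isometries.
\end{proof}

This proves Theorem \ref{main}(b) for $n\ge5$. It also completes (c).
For suppose that the homogeneous metric $g_{\kappa,1}$ had Singer
invariant at most $n-5$. The algebras $\fg_0,\dots,\fg_{n-4}$ do not
depend on $f$. So by Theorem \ref{singer} every $g_{\kappa,f}$ would be
locally homogeneous, which is false.

Dimension four needs a different example. It is the configuration with
$x\ne0$ from the end of the proof of Lemma \ref{case1}, which was
excluded there only by $(H_2)$.

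\begin{proposition}\label{dim4}
There is a complete simply connected Riemannian $4$-manifold which
satisfies $(H_1)$ and is not locally homogeneous.
\end{proposition}

\begin{proof}
The equations
\begin{equation*}
 d\alpha^1=-\alpha^1\alpha^2,\qquad d\alpha^2=-\alpha^1\alpha^3,\qquad
 d\alpha^3=(\alpha^1+\alpha^3)\alpha^2
\end{equation*}
are compatible with $d^2=0$. So they hold for a left invariant coframe
on a simply connected Lie group $G$. On $G\times\reals$, with coordinate
$t$ on $\reals$, declare
\begin{equation*}
 \theta^1=\alpha^1,\qquad\theta^2=\alpha^2,\qquad
 \theta^3=\alpha^3-\tfrac12t^2\alpha^1,\qquad\theta^4=dt+t\alpha^2
\end{equation*}
to be orthonormal. Since $\abs{dt}^2=1+t^2$, the function $t$ is bounded
on bounded sets. As the metric is $G$-invariant, it is complete. We have
$dt=\theta^4-t\theta^2$ and
\begin{align*}
 d\theta^1&=-\theta^1\theta^2,&
 d\theta^3&=(\theta^1+\theta^3)\theta^2+t\,\theta^1\theta^4,\\
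 d\theta^2&=-\theta^1\theta^3,&
 d\theta^4&=\theta^4\theta^2-t\,\theta^1\theta^3 .
\end{align*}
The connection forms are therefore
\begin{gather*}
 \omega_{12}=\theta^1,\qquad\omega_{13}=\omega_{14}=0,\\
 \omega_{23}=\theta^1+\theta^3,\qquad\omega_{24}=\theta^4,\qquad
 \omega_{34}=-t\theta^1 ,
\end{gather*}
and the curvature forms are
\begin{align*}
 \Omega_{12}&=d\theta^1=-\theta^1\theta^2,\\
 \Omega_{13}&=\omega_{12}\omega_{23}=\theta^1\theta^3,\\
 \Omega_{14}&=\omega_{12}\omega_{24}=\theta^1\theta^4,\\
 \Omega_{23}&=d\theta^1+d\theta^3+t\,\theta^4\theta^1=-\theta^2\theta^3,\\
 \Omega_{24}&=d\theta^4-t\,\theta^3\theta^1=-\theta^2\theta^4,\\
 \Omega_{34}&=-d(t\theta^1)-(\theta^1+\theta^3)\theta^4=-\theta^3\theta^4 .
\end{align*}
So the curvature has constant components $R_0$, and the generator $E$ of
the rotations of $e_3,e_4$ annihilates $R_0$. With a suitable sign of
$E$ we have $\omega=\bar\omega+t\theta^1E$, where $\bar\omega$ is
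constant. Hence $\nabla R=\bar\omega\cdot R_0=:R_1$ has constant
components. This is $(H_1)$.

By \eqref{detect}, $R_1(e_1)(e_2,e_1,e_i,e_1)$ is $\pm2$ for $i=3$ and
$0$ for $i=4$. So $E\cdot R_1\ne0$, and the norm of
$\nabla^2R=\bar\omega\cdot R_1+t\,\theta^1\otimes(E\cdot R_1)$ is not
constant.
\end{proof}

This finishes the proof of Theorem \ref{main}.

\section{Curvature homogeneous metrics on closed manifolds}
\label{sec:closed}

We keep the notation of Step 4; in particular $m=n-1$. The following
theorem disproves Gromov's conjecture. It also shows that for $n\ge5$
the order in Theorem \ref{main}(a) cannot be lowered by assuming
compactness.

\begin{theorem}\label{torus}
For each $n\ge4$ there is a homogeneous Riemannian $n$-manifold $M_0$
with the following property. For every $N\ge1$, the torus $T^n$ carries
a smooth family of real analytic metrics $g_y$, parametrized by an open
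ball in $\reals^N$, such that:
\begin{enumerate}
\item every $g_y$ is curvature homogeneous up to order $n-4$, with the
same tensors $R_0,\dots,R_{n-4}$ as $M_0$;
\item no $g_y$ is locally homogeneous;
\item the $g_y$ are pairwise non-isometric. More precisely, the
coordinates of $y$ are the mean values over $(T^n,g_y)$ of certain fixed
polynomials in $\abs{\nabla^{n-3}R}^2$.
\end{enumerate}
\end{theorem}

We need many functions $f$ for which the solution $\Phi$ of
\eqref{metric} is periodic. We start with constant $f$. The required
fact is a classical normal form from stability theory, compare Schwarz
\cite{Schwarz}. We give a proof because we need smooth dependence.

\begin{lemma}\label{inverse}
Let $\chi$ be a real monic polynomial of degree $m$ whose roots have sum
$0$ and real parts less than $1$. There are positive numbers
$\kappa_1,\dots,\kappa_{m-1}$, depending smoothly on $\chi$, such that
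the matrix $S_0-F$ given by \eqref{frenet} has characteristic polynomial
$\chi$.
\end{lemma}

\begin{proof}
Let $W$ be the space of real solutions of $\chi(\frac{d}{dt}+1)y=0$,
identified with $\reals^m$ by the initial values at $0$. The solutions
decay exponentially, so we can give $W$ the inner product of
$L^2(0,\infty)$. The operator $D=\frac{d}{dt}$ on $W$ has trace $-m$ and
satisfies
\begin{equation*}
 \langle Dy,z\rangle+\langle y,Dz\rangle=-y(0)z(0).
\end{equation*}
Its symmetric part is therefore $-m\,e_1e_1^{\top}$, where $e_1$ is
obtained by normalizing the vector which represents evaluation at $0$.
Call its skew-symmetric part $-F$. Then $D+1=S_0-F$ has characteristic
polynomial $\chi$.

The orthogonal complement of the span of $e_1,Fe_1,F^2e_1,\dots$ is
invariant under $D$, and $D=-F$ there. As $D$ has no eigenvalue on the
imaginary axis, this complement is zero. Applying the Gram--Schmidt
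process to $e_1,Fe_1,\dots,F^{m-1}e_1$ gives an orthonormal basis in
which $F$ has the form \eqref{frenet} with all $\kappa_i>0$. Every step
depends smoothly on $\chi$.
\end{proof}

Let $\mathcal B$ be the real Banach space of $1$-periodic functions
$\reals\to\reals$ which extend to bounded holomorphic functions on the
strip $\abs{\operatorname{Im}t}<1$.

\begin{lemma}\label{periodic}
There are positive constants $\kappa=(\kappa_1,\dots,\kappa_{m-2})$ and
a non-empty smooth submanifold $\mathcal N\subset\mathcal B$ of finite
codimension, consisting of positive functions, such that for all
$f\in\mathcal N$ the solution $\Phi$ of \eqref{metric} has period $2m$.
\end{lemma}

\begin{proof}
For $(\kappa,f)\in\reals^{m-2}\times\mathcal B$ let $\Pi(\kappa,f)$ be
the characteristic polynomial of $\Phi(1)$. Since $\tr(S_0-F)=0$, we
have $\det\Phi=1$. So $\Pi$ is a smooth map to the $(m-1)$-dimensional
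affine space of real monic polynomials of degree $m$ with constant term
$(-1)^m$.

Let $\chi_*$ be the real monic polynomial with the roots
\begin{equation*}
 \mu_j=\pi\sqrt{-1}\,(2j-m-1)/m,\qquad1\le j\le m .
\end{equation*}
Their sum is zero, and the $e^{\mu_j}$ are distinct $2m$-th roots of
unity. For $\chi$ near $\chi_*$ with root sum zero, Lemma \ref{inverse}
gives a point $z(\chi)=(\kappa,f)$ with constant $f=\kappa_{m-1}$. The
roots of $\Pi(z(\chi))$ are the exponentials of those of $\chi$. Simple
roots are local coordinates on the space of complex monic polynomials.
Hence $\Pi\circ z$ is a local diffeomorphism at $\chi_*$, and $\Pi$ is a
submersion at $z_*=z(\chi_*)$. Near $z_*$, the level set
$\mathcal Z=\{\Pi=\Pi(z_*)\}$ is thus a submanifold of finite
codimension. We shrink it so that all $\kappa_i$ and $f$ are positive on
$\mathcal Z$.

For $(\kappa,f)\in\mathcal Z$, the matrix $\Phi(1)$ has the distinct
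eigenvalues $e^{\mu_j}$, so $\Phi(1)^{2m}=1$. Since
$\Phi(t+1)=\Phi(t)\Phi(1)$, the solution $\Phi$ has period $2m$.

It remains to fix $\kappa$. Choose a point of $\mathcal Z$ where the map
$\kappa:\mathcal Z\to\reals^{m-2}$ has maximal rank $r$, and choose $r$
components whose differentials are independent there. Near this point,
their common level set is a connected submanifold of codimension $r$ in
$\mathcal Z$. By maximality of $r$, the other components have zero
differential along it. So it is of the form
$\{\kappa\}\times\mathcal N$, with $\mathcal N$ as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{torus}]
Take $\kappa$ and $\mathcal N$ from Lemma \ref{periodic}, and let
$M_0=(\reals^n,g_{\kappa,1})$. For $f\in\mathcal N$, the metric
\eqref{metric} is real analytic and descends to
\begin{equation*}
 T^n=(\reals/2m\integers)\times(\reals^m/\integers^m).
\end{equation*}
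By Proposition \ref{examples} it has the first property. It has the
second one if $f$ is not constant. As $\mathcal N$ is infinite
dimensional, it contains a non-constant function $f_0$.

The volume element is $dt\,dx$, because $\det\Phi=1$. By \eqref{norm},
for $l\ge1$ the mean value of
$\bigl((\abs{\nabla^{n-3}R}^2-c_0)/c_1\bigr)^l$ equals
\begin{equation*}
 I_l(f)=\int_0^1f(t)^{2l}\,dt .
\end{equation*}
The differential of $I_l$ at $f_0$ is
$h\mapsto2l\int_0^1f_0^{2l-1}h\,dt$. These functionals are linearly
independent on $\mathcal B$, since $\mathcal B$ contains the
trigonometric polynomials and the values of $f_0$ fill an interval. The
tangent space $T_{f_0}\mathcal N$ has finite codimension, so their
restrictions to it still span an infinite dimensional space. Choose
$l_1,\dots,l_N$ for which the restrictions are independent. Then
$(I_{l_1},\dots,I_{l_N}):\mathcal N\to\reals^N$ is a submersion at
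$f_0$. It has a smooth local section $y\mapsto f_y$ through $f_0$,
consisting of non-constant functions. The metrics
$g_y=g_{\kappa,f_y}$ have all three properties.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BKV}
E.~Boeckx, O.~Kowalski and L.~Vanhecke,
\emph{Riemannian manifolds of conullity two}, World Scientific, 1996.

\bibitem{BdS}
A.~Borel and J.~de Siebenthal,
\emph{Les sous-groupes ferm\'es de rang maximum des groupes de Lie clos},
Comment. Math. Helv. \textbf{23} (1949), 200--221.

\bibitem{BLS}
T.~C. Burness, M.~W. Liebeck and A.~Shalev,
\emph{The length and depth of compact Lie groups},
Math. Z. \textbf{294} (2020), 1457--1476.

\bibitem{FKM}
D.~Ferus, H.~Karcher and H.-F. M\"unzner,
\emph{Cliffordalgebren und neue isoparametrische Hyperfl\"achen},
Math. Z. \textbf{177} (1981), 479--502.

\bibitem{Gilkey}
P.~B. Gilkey,
\emph{The geometry of curvature homogeneous pseudo-Riemannian manifolds},
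Imperial College Press, 2007.

\bibitem{GN}
P.~Gilkey and S.~Nik\v{c}evi\'c,
\emph{Complete $k$-curvature homogeneous pseudo-Riemannian manifolds},
Ann. Global Anal. Geom. \textbf{27} (2005), 87--100.

\bibitem{Gromov}
M.~Gromov, \emph{Partial differential relations}, Springer, 1986.

\bibitem{KTV1}
O.~Kowalski, F.~Tricerri and L.~Vanhecke,
\emph{Curvature homogeneous Riemannian manifolds},
J. Math. Pures Appl. \textbf{71} (1992), 471--501.

\bibitem{KTV2}
O.~Kowalski, F.~Tricerri and L.~Vanhecke,
\emph{Curvature homogeneous spaces with a solvable Lie group as
homogeneous model}, J. Math. Soc. Japan \textbf{44} (1992), 461--484.

\bibitem{Meusers}
C.~Meusers, \emph{High Singer invariant and equality of curvature},
Bull. Belg. Math. Soc. Simon Stevin \textbf{9} (2002), 491--502.

\bibitem{NT}
L.~Nicolodi and F.~Tricerri,
\emph{On two theorems of I.~M.~Singer about homogeneous spaces},
Ann. Global Anal. Geom. \textbf{8} (1990), 193--209.

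\bibitem{Nikolayevsky}
Y.~Nikolayevsky, \emph{Osserman manifolds of dimension 8},
Manuscripta Math. \textbf{115} (2004), 31--53.

\bibitem{Schick}
T.~Schick, \emph{Manifolds with boundary and of bounded geometry},
Math. Nachr. \textbf{223} (2001), 103--120.

\bibitem{Schwarz}
H.-R. Schwarz,
\emph{Ein Verfahren zur Stabilit\"atsfrage bei Matrizen-Eigenwertproblemen},
Z. Angew. Math. Phys. \textbf{7} (1956), 473--500.

\bibitem{Sekigawa75}
K.~Sekigawa, \emph{On the Riemannian manifolds of the form $B\times_fF$},
K\=odai Math. Sem. Rep. \textbf{26} (1975), 343--347.

\bibitem{Sekigawa77}
K.~Sekigawa, \emph{On some 3-dimensional curvature homogeneous spaces},
Tensor (N.S.) \textbf{31} (1977), 87--97.

\bibitem{SSV92}
K.~Sekigawa, H.~Suga and L.~Vanhecke,
\emph{Four-dimensional curvature homogeneous spaces},
Comment. Math. Univ. Carolin. \textbf{33} (1992), 261--268.

\bibitem{SSV95}
K.~Sekigawa, H.~Suga and L.~Vanhecke,
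\emph{Curvature homogeneity for four-dimensional manifolds},
J. Korean Math. Soc. \textbf{32} (1995), 93--101.

\bibitem{Singer}
I.~M. Singer, \emph{Infinitesimally homogeneous spaces},
Comm. Pure Appl. Math. \textbf{13} (1960), 685--697.

\bibitem{Takagi}
H.~Takagi, \emph{On curvature homogeneity of Riemannian manifolds},
T\^ohoku Math. J. \textbf{26} (1974), 581--585.

\bibitem{TV81}
F.~Tricerri and L.~Vanhecke,
\emph{Curvature tensors on almost Hermitian manifolds},
Trans. Amer. Math. Soc. \textbf{267} (1981), 365--398.

\bibitem{TV89}
F.~Tricerri and L.~Vanhecke,
\emph{Curvature homogeneous Riemannian manifolds},
Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{22} (1989), 535--554.

\end{thebibliography}

\end{document}
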